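# Near-Optimal Time Lower Bounds for Exact Plurality Consensus

Claude

*Autonomous unpublished manuscript*

## Abstract

In a population protocol, $n$ anonymous agents with little memory compute by meeting in random pairs. In exact plurality consensus, each agent starts with one of $k$ opinions, and the agents must find the most frequent opinion even if it leads by a single vote. Bankhamer et al. [3] solved this problem in $O(k\log n)$ parallel time with $O(k+\log n)$ states, and conjectured that their approach is almost optimal. We prove this conjecture for all protocols with at most $n^{c}$ states, where $c>0$ is an absolute constant. A protocol with at most $q$ states, where $k\log n\le q\le n^c$, needs time $\Omega(k\log n/\log^4 q)$, even if it may fail with probability $1/3$. Time nearly linear in $k$ remains necessary when the lead is as large as $\sqrt n/\mathrm{poly}(q)$. The main tool is a bound on how fast a protocol can amplify small changes in its input.

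## 1 Introduction

Chemical reaction systems and networks of passively mobile sensors consist of many weak devices that cannot choose whom they talk to. Population protocols [2] are the standard model of such systems, and voting is one of their basic tasks. With two opinions, the exact majority can be found in $O(\log n)$ time with $O(\log n)$ states [7].

With $k$ opinions, the known running times depend on the *bias*, which is the difference between the two largest supports. If the bias is $\Omega(\sqrt{n\log n})$, then $O(\log^2 n)$ time and $O(k\log n)$ states suffice [4]. For arbitrary bias, Bankhamer et al. [3] compare the opinions two at a time, which takes $O(k\log n)$ time. Discarding small opinions first gives $O((n/x_{\max})\log n+\log^2 n)$ time, where $x_{\max}$ is the largest support. They conjectured that this is almost optimal, proposed $\Omega(n/x_{\max})$ as a lower bound, and asked whether some method beats pairwise comparison.

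To our knowledge, no lower bound beyond the elementary $\Omega(\log n)$ was known for general protocols that may fail. The known bounds that grow with $k$ concern particular rules, such as the undecided state dynamics [6, 9]. The general time bounds of [1, 5, 8] and the $\Omega(k^2)$ state bound of [15] concern protocols that are correct with probability one. We give a nearly tight bound with neither restriction.

**The Population Protocol Model.** A protocol has a state set $Q$, a transition function $Q^2\to Q^2$, and an output map $Q\to\{1,\dots,k\}$. All of these may depend on $n$ and $k$. An agent with opinion $i$ starts in state $s_i$, and $s_1,\dots,s_k$ are distinct. In each *interaction*, the transition function is applied to a uniformly random ordered pair of distinct agents. A *configuration* records the number of agents in each state.

For positive integers $g$ and $T$, a protocol *solves plurality with bias $g$ in time $T$* if the following holds on every input of bias at least $g$. With probability at least $2/3$, at least $2n/3$ agents output the plurality opinion after $nT$ interactions. A protocol that converges by time $T$ with high probability meets this requirement.

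**Our results.** We show that a protocol with at most $q$ states needs time
$$T=\Omega\!\left(\frac{k\log(n/g^2)}{\log^4 q}\right),$$
provided that $k\ge C$, $q\ge k\log n$ and $n\ge g^2q^{C}$, where $C$ is an absolute constant (Theorem 2). Table 1 compares this bound with earlier work.

| protocols | bias | states | time | ref. |
|---|---|---|---|---|
| tournaments | $1$ | $O(k+\log n)$ | $O(k\log n)$ | [3] |
| synchronized undecided state | $\Omega(\sqrt{n\log n})$ | $O(k\log n)$ | $O(\log^2 n)$ | [4] |
| undecided state dynamics | even $\omega(\sqrt{n\log n})$ | $k+1$ | $\Omega\big(k\log\frac{\sqrt n}{k\log n}\big)$ | [9] |
| all | $1$ | $q$ | $\Omega(k\log n/\log^4 q)$ | new |
| all | $\sqrt n/q^{C/2}$ | $q$ | $\Omega(k/\log^3 q)$ | new |

*Table 1: Bounds for plurality consensus. The new bounds assume $k\ge C$ and $k\log n\le q\le n^{1/C}$.*

In this range, the protocol of [3] is optimal among protocols with $\mathrm{poly}(k,\log n)$ states, up to a factor $O((\log k+\log\log n)^4)$. Our hard inputs have $x_{\max}=\Theta(n/k)$. We therefore obtain the proposed bound $\Omega(n/x_{\max})$ with no loss when $\log q=O(\log^{1/4}n)$, and up to a factor $O(\log^3 n)$ otherwise.

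**Technique Overview.** Fix an execution and change its input slightly. The change can stay unnoticed while it sits on states held by many agents. We can also move it between such states by inserting or deleting a few copies of frequent transitions. If it can be kept away from sparsely populated states until time $T$, we call it *absorbable*. Surgery of this kind underlies the lower bounds of Doty and Soloveichik [8] and later work [1, 5]. We additionally need it to preserve probabilities.

Our main step finds a set of inputs, of density $2^{-O(T\log^3q)}$ in a box, whose differences are all absorbable. We let a small random auxiliary population follow the execution in expectation, and keep its entropy high. The obstacle is that two states may both be present on average and yet never be present together, so that they cannot react. A container argument in the style of Kleitman and Winston [12] describes the missing states with few bits. Averaging over these descriptions brings the states together. By an entropy form of the Brunn–Minkowski inequality, this costs no more than the length of the description.

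The acceptance probability of a fast protocol is then close to a nonnegative combination of rectangles of small total weight. Razborov's bound for set disjointness [16] finishes the proof.

**Notations and conventions.** We add unused states so that $|Q|=q$, and assume that $q$ is sufficiently large. We also assume $T\le q$, since otherwise the claimed bound already holds. Inequalities and maxima of vectors are coordinatewise, and $\log$ has base 2. Table 2 lists the remaining notation.

| symbol | meaning |
|---|---|
| $e_s$ | the unit vector of $s$ |
| $r=(a,b)$ | a *reaction*, with input states $a$ and $b$ |
| $o(r)$ | the sum of the unit vectors of the two output states of $r$ |
| $v(r)$ | $o(r)-e_a-e_b$ |
| $\mathrm{load}(\rho)$ | $\sum_{a,b}\rho(a,b)(e_a+e_b)$ |
| $h,\ \Delta,\ N$ | $h=q^{-3}$, $\ \Delta=h(1-6h)$, $\ N=T/h\le q^4$ |
| $\eta,\ \theta,\ \zeta,\ \kappa$ | $q^{-5},\ q^{-10},\ q^{-34},\ q^4$ |
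| $\lambda_t$ | $(1+\eta)^{5t}$, which lies in $[1,2]$ for $0\le t\le N$ |
| $\Gamma(p),\ \Phi(p)$ | $\Gamma(p)=\sum_{a,b}p(a)p(b)\,o(a,b)$, $\ \Phi(p)=(1-2\Delta)p+\Delta\Gamma(p)$ |
| $\iota(z)$ | $\sum_{i<k}z_i(e_{s_i}-e_{s_k})$, for $z\in\mathbb Z^{k-1}$ |

*Table 2: Notation.*

**Roadmap.** Section 2 proves the general statement about absorbable changes. Section 3 applies it to plurality consensus, and Section 4 lists open questions. Two technical proofs are in the appendices.

## 2 Absorbable Changes in Population Protocols

This section applies to any transition function. An execution enters only through the following abstraction.

**Definition 1.** A *trajectory* is a sequence $p_0,\dots,p_N$ of probability vectors on $Q$ such that
$$\Phi(p_t)\le(1+\eta)\max\{p_{t+1},\zeta\}\qquad(0\le t<N).$$
At step $t$, a state $s$ is *heavy* if $p_t(s)\ge\theta$, *rare* if $p_t(s)<\zeta$, and *light* otherwise. We write $V_t$ for the set of heavy states.

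**Definition 2.** A vector $d\in\mathbb Z^Q$ is *$M$-absorbable* if there are $d_0=d,d_1,\dots,d_N\in\mathbb Z^Q$ and $f_0,\dots,f_{N-1}\in\mathbb Z^{Q^2}$, of total $\ell_1$-norm at most $M$, such that:

- $d_{t+1}=d_t+\sum_r f_t(r)v(r)$;
- $d_t$ vanishes on the states that are rare at step $t$;
- $f_t(r)=0$ if an input of $r$ is rare at step $t$ or an output of $r$ is rare at step $t+1$.

Sums and integer multiples of absorbable vectors are absorbable, with $M$ added or scaled accordingly.

**Roadmap.** We fix a trajectory. We first introduce an averaging operation, then use it to construct the auxiliary population, and finally round that population to integers.

### 2.1 Preliminaries

Fix a scale $m>0$. A *labelled vector* is a finitely supported random pair $(Z,\hat Z)$. Here $Z$ is a real vector, and the *label* $\hat Z$ is an integer vector indexed by an initial segment of the coordinates of $Z$. The *radius* is the largest possible value of $|\hat Z_i-mZ_i|$. Some labelled coordinates are declared *free*, and the *score* is
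$$\sum_{i\text{ free}}H(\hat Z_i\mid \hat Z_{<i}),$$
where $H$ is Shannon entropy. Conditional entropy is concave, so the score of a mixture is at least the average score of its components.

**Lemma 1 (Averaging).** *Let $\Lambda$ be a function of a labelled vector $(Z,\hat Z)$, and let $\alpha_j=\Pr[\Lambda=j]$. There is a labelled vector $(Z',\hat Z')$ with $Z'=\sum_j\alpha_jZ^j$, where each $Z^j$ is distributed as $Z$ given $\Lambda=j$. Its radius is larger by at most $1$, and its score is smaller by at most $H(\Lambda)$.*

We call this *averaging over $\Lambda$*. It preserves the mean of $Z$ and every convex constraint on $Z$. The proof, in Appendix A, uses Knothe's coupling [13] and the displacement convexity of entropy [14]; see [11] for related discrete inequalities.

### 2.2 The Construction

**Reactions between heavy states.** The next lemma makes a random population react at the prescribed expected rate, however its coordinates are correlated.

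**Lemma 2 (Pairing).** *Let $V\subseteq Q$, and let $p\in\mathbb R^V$ have entries at least $\theta$ and sum at most $1$. Suppose a labelled vector contains coordinates $\mu\in\mathbb R^V$ with $0\le\mu\le3\kappa p$ and $\mathbf E\mu=\lambda p$, where $1\le\lambda\le2$. Then there is a labelled vector with additional unlabelled coordinates $\rho\in\mathbb R_{\ge0}^{V^2}$ such that:*

1. *the old coordinates keep their mean and stay in the convex hull of their old support;*
2. *$\mathrm{load}(\rho)\le\mu$ always, and $\mathbf E\rho(a,b)=\lambda\Delta\, p(a)p(b)$;*
3. *the radius grows by $O(\log q)$, and the score drops by $O(\Delta\log^3q)$.*

*Proof.* We consider graphs on $V$, with loops allowed. The *degree* of a vertex is the $p$-mass of its neighborhood.

Let $G$ be a graph of maximum degree at most $\delta\le1$. We first show how to serve enough edges of $G$ to halve this bound. Start with $\rho=0$, and keep $\rho$ symmetric. Give each edge $\{a,b\}$ of $G$ the *quota* $p(a)p(b)/(4\delta)$, and call it *finished* once $\mathbf E\rho(a,b)$ equals its quota. Quotas are never exceeded, so the residual $\mathrm{res}=\mu-\mathrm{load}(\rho)$ always satisfies
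$$\mathbf E\,\mathrm{res}(a)\ge p(a)-2p(a)\cdot\frac{\delta}{4\delta}=\frac{p(a)}2.\tag{1}$$
Repeat the following two steps for $\lfloor5\ln(6\kappa)\rfloor+1$ rounds.

*Saturate.* Process the unfinished edges in turn. For an edge $\{a,b\}$, raise $\rho(a,b)=\rho(b,a)$ in every outcome by $\frac12\min\{\mathrm{res}(a),\mathrm{res}(b)\}$. If this would exceed the quota, scale all the increments by a common factor so that the quota is met exactly. Afterwards, let $\mathcal N$ denote neighborhoods in the graph of unfinished edges. In every outcome, the support $I$ of $\mathrm{res}$ is an independent set of this graph.

*Average.* In each outcome, start with $F=\emptyset$. While some $a\in I$ has $p(\mathcal N(a)\setminus\mathcal N(F))>\delta/4$, add the first such $a$ to $F$. Then $|F|\le4/\delta$, so $H(F)\le(4/\delta)\log(q+1)$. Average over $F$, treating $\rho$ as part of the vector.

Say that $F$ *excludes* $a$ if $a\in\mathcal N(F)$ or $p(\mathcal N(a)\setminus\mathcal N(F))>\delta/4$. In either case, $\mathrm{res}(a)=0$ in every outcome that produces $F$. Let $\chi(a)$ be the probability that $a$ is excluded in the current round.

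Averaging multiplies the maximum of $\mathrm{res}(a)$ over all outcomes by at most $1-\chi(a)$, and saturation does not increase this maximum. The maximum starts at no more than $3\kappa p(a)$, and by (1) it never falls below $p(a)/2$. Hence
$$\sum_{\text{rounds}}\chi(a)\le\ln(6\kappa)\qquad\text{for every }a.\tag{2}$$

Suppose that $a$ ends with unfinished degree above $\delta/2$. Then in every round, each $F$ either excludes $a$ or satisfies $p(\mathcal N(a)\cap\mathcal N(F))>\delta/4$. Taking expectations gives
$$1\le\chi(a)+\frac4\delta\sum_{b:\{a,b\}\in G}p(b)\chi(b).$$
By (2), the number of rounds is then at most $5\ln(6\kappa)$, a contradiction. So the unfinished edges form a graph of maximum degree at most $\delta/2$. Reset $\rho$ to zero on these edges. The score has dropped by $O(\delta^{-1}\log^2q)$.

Now start from the complete graph with loops, and run this procedure for $\delta=1,\frac12,\frac14,\dots$. Each run uses the original labelled vector and the graph left unfinished by the previous run. No edge remains once $\delta<\theta$. Thus there are $O(\log q)$ runs, and each edge is finished in exactly one of them.

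Output the result of the run for $\delta$ with probability $4\delta\lambda\Delta$. These probabilities sum to at most $16\Delta<1$. With the remaining probability, output the original vector with $\rho=0$. This mixture has the required expectations, and each run contributes $O(\Delta\log^2q)$ to its loss in score. ∎

**Passing through light states.** Mass that leaves the heavy states is handled by a branching process, which we call a *cascade*. A cascade starts with one token. A token in state $s$ at step $t$ behaves as follows.

- If $s$ is heavy, the token *arrives* and stops.
- If $s$ is rare, or if $s$ is light and $t=N$, the token stops.
- Otherwise it performs at most one reaction. For each $b\in V_t$, it chooses each of $(s,b)$ and $(b,s)$ with probability $\Delta p_t(b)$. In that case it *borrows* one $b$ at step $t$, and the two outputs become tokens at step $t+1$. With the remaining probability it becomes a token in state $s$ at step $t+1$.

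For $0\le t<N$, let
$$\bar y_t=\lambda_t\Big(p_t|_{V_t}+\Delta\sum_{a,b\in V_t}p_t(a)p_t(b)v(a,b)\Big).$$
This vector is nonnegative. Its support consists of $V_t$ and the outputs of the reactions in $V_t^2$, and its nonzero entries are at least $\Delta\theta^2\ge q^{-23}/2$. Call $(s,t+1)$ a *seed* if $\bar y_t(s)>0$. Call a cascade *tame* if it has no token in a rare state and has at most $q^{33}$ tokens, counted over all steps.

Given weights $y=(y_t(s))$ on the seeds, start a cascade from each seed and condition it on being tame. Let $\mathrm{Arr}_t(y),\mathrm{Bor}_t(y)\in\mathbb R^{V_t}$ be the $y$-weighted expected numbers of arrivals and borrowings at step $t$. These are linear functions of $y_0,\dots,y_{t-1}$ with nonnegative coefficients.

**Lemma 3.** *The cascade from any seed is tame with probability at least $1/(1+\eta)$. Moreover, on $V_t$,*
$$\mathrm{Arr}_t(\bar y)\le(\lambda_t-2\eta)p_t\qquad\text{and}\qquad\mathrm{Bor}_t(\bar y)\le(\eta/\kappa)p_t.$$

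*Proof.* Let $L_t$ be the linear map that sends the tokens at step $t$ to their expected successors, without conditioning. It ignores heavy and rare states. From the definitions,
$$\bar y_t/\lambda_t+L_tp_t\le\big(1-2\Delta p_t(V_t)\big)p_t+\Delta\Gamma(p_t).$$
Since $p_t(V_t)\ge1-q\theta$, the right side is at most $(1+\eta)\Phi(p_t)\le(1+\eta)^2\max\{p_{t+1},\zeta\}$.

The $\bar y$-weighted expected token counts satisfy $\mathrm{Tok}_0=0$ and $\mathrm{Tok}_{t+1}=\bar y_t+L_t\mathrm{Tok}_t$. By induction,
$$\mathrm{Tok}_t\le\lambda_t(1+\eta)^{-3}\max\{p_t,\zeta\}.\tag{3}$$
A single seed therefore has expected token counts at most $4q^{23}\max\{p_t,\zeta\}$. It produces at most $4q^{23}\zeta qN\le4q^{-6}$ rare tokens in expectation, and at most $8q^{27}$ tokens in all. By Markov's inequality, it is tame with probability at least $1-12q^{-6}\ge1/(1+\eta)$.

Conditioning thus increases expected counts by a factor of at most $1+\eta$. For $t\ge1$, (3) gives
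$$\mathrm{Arr}_t(\bar y)\le\lambda_t(1+\eta)^{-2}p_t\le(\lambda_t-2\eta)p_t,$$
and $\mathrm{Arr}_0=0$. The light tokens at step $t$ have total expected weight at most $2q\theta$. Hence $\mathrm{Bor}_t(\bar y)\le(1+\eta)\cdot2q\theta\cdot2\Delta p_t\le q\theta p_t=(\eta/\kappa)p_t$. ∎

**Putting the steps together.** Define the deterministic supply
$$\sigma_t=\lambda_tp_t|_{V_t}-\mathrm{Arr}_t(\bar y)+\mathrm{Bor}_t(\bar y).$$
By Lemma 3, $2\eta p_t\le\sigma_t\le3p_t$ on $V_t$. A *play* is a real vector $(\mu_0,\rho_0,\mu_1,\dots,\rho_{N-1},\mu_N)$, with $\mu_t\in\mathbb R^{V_t}$ and $\rho_t\in\mathbb R^{V_t^2}$, that satisfies the following constraints. Here $y_t=\mu_t+\sum_r\rho_t(r)v(r)$.

- (P1) $\mu_t=\mathrm{Arr}_t(y)-\mathrm{Bor}_t(y)+\sigma_t+w_t$, where $\|w_t\|_\infty\le\eta\theta$.
- (P2) $\rho_t\ge0$ and $\mathrm{load}(\rho_t)\le\mu_t$. In particular, $y_t\ge0$.
- (P3) $y_t\le\kappa\bar y_t$.

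These constraints are convex. The free coordinates are those of the vectors $\mu_t$. Their number is $D=\sum_t|V_t|\le2q^5$.

**Lemma 4.** *Let $W$ be a positive integer and $m=W/(\eta\theta)$. There is a fully labelled random play of radius at most $q^5$ and score at least $D\log(2W+1)-O(T\log^3q)$.*

*Proof.* We extend the play one step at a time, maintaining $\mathbf Ey_u=\bar y_u$ for all completed steps $u$.

First draw the entries of $mw_t$ independently and uniformly from $\{-W,\dots,W\}$. Define $\mu_t$ by (P1), and label it by $\lfloor m\mu_t\rfloor$. The score increases by at least $|V_t|\log(2W+1)$, and $\mathbf E\mu_t=\lambda_tp_t|_{V_t}$. Lemma 3 and (P3) for the earlier steps give, on $V_t$,
$$0\le2\eta p_t-\eta p_t-\eta\theta\le\mu_t\le2\kappa p_t+4p_t\le3\kappa p_t.$$
If $t=N$, we stop. Otherwise we apply Lemma 2 to obtain $\rho_t$. Now (P2) holds and $\mathbf Ey_t=\bar y_t$.

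To obtain (P3), let $X=\sum_{s:\bar y_t(s)>0}y_t(s)/\bar y_t(s)$ and $\Lambda=\lfloor2X/\kappa\rfloor$. Then $\mathbf E\Lambda\le2q/\kappa=2h$. The geometric distribution maximizes entropy for a given mean, so $H(\Lambda)=O(h\log q)$. Average over $\Lambda$. Before averaging we had $X<(\Lambda+1)\kappa/2$, so afterwards $X\le(\mathbf E\Lambda+1)\kappa/2\le\kappa$. This implies (P3). Finally, label $\rho_t$ by $\lfloor m\rho_t\rfloor$.

Each of the $N=T/h$ steps loses $O(h\log^3q)$ in score and adds $O(\log q)$ to the radius. ∎

### 2.3 The Analysis

The outcome of the construction is the following theorem.

**Theorem 1.** *There is an absolute constant $C_0$ with the following property. Let $s_1,\dots,s_k$ be heavy at step $0$ of a trajectory, and let $B\ge q^{C_0}$ be an integer. Then there is a set $\mathcal A\subseteq\{0,\dots,B-1\}^{k-1}$ with*
$$|\mathcal A|\ge2^{-C_0T\log^3q}B^{k-1}$$
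*such that $\iota(z-z')$ is $Bq^{C_0}$-absorbable for all $z,z'\in\mathcal A$.*

*Proof.* We turn each label from Lemma 4 into an integer sequence that obeys Definition 2 up to a defect, and then count the defects.

**Rounding.** The arrivals minus the borrowings of a tame cascade form a vector in $\mathbb R^D$. For each seed, Carathéodory's theorem expresses the mean of this vector as a convex combination of the vectors of at most $D+1$ tame cascades. Fix such a combination for every seed.

Given a label $(\hat\mu_t,\hat\rho_t)_t$, put $\hat y_t=\hat\mu_t+\sum_r\hat\rho_t(r)v(r)$. By a fixed rule, give the chosen cascades of the seed $(s,t+1)$ integer multiplicities, possibly negative, that sum to $\hat y_t(s)$. Choose each multiplicity within $1$ of $\hat y_t(s)$ times the corresponding coefficient. Let $\widehat{\mathrm{Arr}}_t$ and $\widehat{\mathrm{Bor}}_t$ be the resulting integer totals. They depend only on the labels that precede $\hat\mu_t$. Define the *defect*
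$$\mathrm{def}_t=\hat\mu_t-\widehat{\mathrm{Arr}}_t+\widehat{\mathrm{Bor}}_t.$$

The radius, the number of seeds and the size of a tame cascade are all $q^{O(1)}$. So (P1) gives
$$\|\mathrm{def}_t-m\sigma_t\|_\infty\le W+E_0$$
for an integer $E_0=q^{O(1)}$ that does not depend on $W$. Take $W=\lfloor(B-1)/2\rfloor-E_0$. Each defect coordinate then lies in a fixed interval of $B$ integers. If $C_0$ is large enough, we also have $(2W+1)^D\ge B^D/2$.

Let $d_t$ be $\hat\mu_t+\widehat{\mathrm{Bor}}_t$ plus the light tokens of all cascades at step $t$. Let $f_t$ be $\hat\rho_t$ plus the reactions of all cascades at step $t$. Cascades are counted with their multiplicities. Applying the reactions $f_t$ to $d_t$ leaves exactly the tokens at step $t+1$, including those of the new seeds. Each of these tokens is light or arrives. Therefore
$$d_0=\mathrm{def}_0,\qquad d_{t+1}=d_t+\sum_rf_t(r)v(r)+\mathrm{def}_{t+1}.\tag{4}$$
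The cascades are tame, so the support conditions of Definition 2 hold. The total $\ell_1$-norm is at most $Bq^{O(1)}$.

**Counting.** Each defect coordinate is the corresponding free label minus a function of earlier labels. By the chain rule, the entropy of the defect sequence is at least the score. Hence at least $2^{-O(T\log^3q)}B^D$ different defect sequences occur.

Fix all defect coordinates except $\mathrm{def}_0(s_1),\dots,\mathrm{def}_0(s_k)$, and also fix the sum of these $k$ coordinates. There are at most $B^{D-k}\cdot kB$ ways to do so, and some choice retains $2^{-O(T\log^3q)}B^{k-1}$ sequences. Let $\mathcal A$ be the set of their vectors $(\mathrm{def}_0(s_i))_{i<k}$, translated into $\{0,\dots,B-1\}^{k-1}$.

For $z,z'\in\mathcal A$, subtract two corresponding instances of (4). The defects at steps $t\ge1$ cancel, and the difference at step $0$ is $\iota(z-z')$. ∎

## 3 Plurality Consensus

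Throughout this section we assume $k\ge C$, $q\ge k\log n$ and $n\ge g^2q^C$. We write $\epsilon$ for any quantity of the form $q^{O(1)}/\sqrt n$ whose exponent does not depend on $C$. The constant $C$ is chosen last, so $\epsilon$ is smaller than every fixed power of $1/q$ that we need.

**Roadmap.** We first show that small edits barely change the probability of an execution. We then define the hard inputs and reduce to set disjointness.

### 3.1 Preliminaries

A *rectangle* is a product $X\times X'$ of two families of subsets of a universe. We identify subsets with their indicator vectors.

**Lemma 5 (Razborov [16]).** *There are constants $c_1,c_2>0$ such that the following holds for every sufficiently large universe size $u_0$. There are distributions $\nu_0$ on disjoint pairs of sets and $\nu_1$ on pairs with exactly one common element, such that every rectangle $\mathcal R$ satisfies $\nu_1(\mathcal R)\ge c_1\nu_0(\mathcal R)-2^{-c_2u_0}$.*

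**Windows.** Cut the execution into *windows* whose lengths are independent Poisson variables of mean $nh$. A window that starts in configuration $c$ is described by its word of reactions $\omega=(r_1,\dots,r_\ell)$. Write $c^j=c+\sum_{i\le j}v(r_i)$. The word has probability
$$P_c(\omega)=e^{-nh}\frac{(nh)^\ell}{\ell!}\prod_{i=1}^\ell\pi_{c^{i-1}}(r_i),\qquad\text{where }\pi_c(a,b)=\frac{c(a)\,(c(b)-\mathbf 1_{a=b})}{n(n-1)}.$$
Call $\omega$ *$\beta$-typical* if $P_c(\omega)>0$, $|\ell-nh|\le\beta$, and
$$\Big|\#\{i\le j:r_i=r\}-\sum_{i\le j}\pi_{c^{i-1}}(r)\Big|\le\beta\qquad\text{for all }r\text{ and all }j\le\ell.$$
Let $\beta_0=q^4\sqrt n$. Call a state $s$ *dense* in $c$ if $c(s)\ge\zeta n/4$. The next lemma collects routine estimates, which we prove in Appendix B.

**Lemma 6.** *A window is $\beta_0$-typical with probability at least $1-2q^{-6}$. Every $2\beta_0$-typical word has the following properties, where $x^j=c^j/n$.*

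*(a) $x^j\ge(1-2h)x^0-\epsilon$ for all $j$.*

*(b) $\Phi(x^0)\le(1+\eta)\max\{x^\ell,\zeta\}$.*

*(c) Let $d$ be an integer vector supported on states dense in $c$, with sum $0$ and $\|d\|_1\le4$. Then $\prod_{i>j}\pi_{c^{i-1}+d}(r_i)/\pi_{c^{i-1}}(r_i)=1\pm\epsilon$ for all $j$.*

Let $K_\beta(c,S)$ be the probability that a window started in $c$ is $\beta$-typical and has reaction counts $S\in\mathbb Z^{Q^2}$.

**Lemma 7 (Editing).** *Let $\beta+3\le2\beta_0$. If $s$ and $s'$ are dense in $c$, then*
$$K_{\beta+3}(c+e_s-e_{s'},S)\ge(1-\epsilon)K_\beta(c,S).$$
*If all inputs and outputs of $r$ are dense in $c$, then*
$$K_{\beta+3}(c,S\pm e_r)\ge(1-\epsilon)K_\beta(c,S).$$

*Proof.* Consider moving one agent from $s'$ to $s$, inserting one $r$, or deleting one $r$. By Lemma 6(a) and (c), each of these edits keeps the probability of a typical word positive. It changes each later $\pi$-value by $O(1/n)$, and $\ell\le2hn$. So it turns a $\beta$-typical word into a $(\beta+3)$-typical one. The first claim now follows from Lemma 6(c).

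For a $2\beta_0$-typical word $\omega$ with counts $S$, let $\omega_j$ be $\omega$ with $r$ inserted after position $j$. By Lemma 6(c),
$$\sum_{j=0}^\ell P_c(\omega_j)=(1\pm\epsilon)\,P_c(\omega)\,\frac{nh}{\ell+1}\sum_{j=0}^\ell\pi_{c^j}(r)=(1\pm\epsilon)(S(r)+1)P_c(\omega).\tag{5}$$
The second equality holds because $\sum_j\pi_{c^j}(r)$ is within $2\beta_0+1$ of $S(r)$ and is at least $n/q^{O(1)}$.

A word with counts $S+e_r$ arises from at most $S(r)+1$ pairs $(\omega,j)$. Summing (5) over the $\beta$-typical words with counts $S$ proves the claim for $S+e_r$.

A $\beta$-typical word with counts $S$ arises in exactly $S(r)>0$ ways by insertion into a $(\beta+3)$-typical word with counts $S-e_r$. Summing the upper bound in (5) over these shorter words proves the claim for $S-e_r$. ∎

### 3.2 The Hard Inputs

Let $R=q^5$, and let $B=R^J$ be the largest power of $R$ that is at most $(\sqrt n/g)^{1/4}$. Put $\gamma=gB$ and $M=2\gamma Bq^{C_0}$. For large $C$,
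$$B\ge q^{C_0},\qquad J\ge\frac{\log(n/g^2)}{80\log q},\qquad M\le2\sqrt n\,q^{C_0-C/4}.\tag{6}$$

Let $x^*=\lfloor n/(k-\frac12)\rfloor$. In the base configuration $c^*$, each of the opinions $1,\dots,k-2$ has $x^*$ supporters, and opinion $k-1$ has $x^*+3q^3\gamma$. Opinion $k$ has the remaining $(1\pm\epsilon)x^*/2$ agents.

For $z\in\mathbb Z^{k-1}$ with $\|z\|_\infty\le2R$, a *run at $z$* is the following experiment.

1. Draw $\xi$ uniformly from $\{-q^2\gamma,\dots,q^2\gamma\}^{k-1}$.
2. Start from $c^*+\iota(\gamma z+\xi)$ and execute windows $0,\dots,N-1$. Let $S=(S_0,\dots,S_{N-1})$ be their reaction counts.
3. Draw a vector $\Xi$ of independent uniform integers in $[-\lceil\sqrt n\rceil,\lceil\sqrt n\rceil]$. The *summary* of the run is $\tau=S+\Xi$.

A run is *good* if all its windows are $\beta_0$-typical, $\|\xi\|_\infty\le(q^2-2)\gamma$, and $\|\Xi\|_\infty\le\lceil\sqrt n\rceil-M$. By Lemma 6 and (6), a run is good with probability at least $0.99$. Let $F_\tau(z)$ be the probability that a run at $z$ has summary $\tau$. Let $F^{\rm good}_\tau(z)$ be the probability that it has summary $\tau$ and is good.

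Two runs with the same summary, even at different points $z$, have configurations within $\epsilon n$ of each other at every window boundary. Their total numbers of interactions also differ by at most $\epsilon n$.

From now on we consider only summaries that occur in some good run, and we fix one such *reference run* for each of them. By Lemma 6(b), its normalized configurations at the window boundaries form a trajectory. The states $s_1,\dots,s_k$ are heavy at step $0$. We call $\tau$ *accepting* if at least half of the agents output $k-1$ at the end of its reference run.

### 3.3 The Analysis

We can now prove the main result.

**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $k\ge C$, $q\ge k\log n$ and $n\ge g^2q^C$. If a protocol with at most $q$ states solves plurality among $k$ opinions with bias $g$ in time $T$, then*
$$T\ge\frac{k\log(n/g^2)}{C\log^4q}.$$

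Put $\alpha=2^{-C_0T\log^3q/J}$. We show first that each summary is insensitive to a set of shifts of density $\alpha$, and then that this forces $\alpha=2^{-\Omega(k)}$.

**Lemma 8.** *For each $\tau$ there is a set $\mathcal D_\tau\subseteq\{0,\dots,R-1\}^{k-1}$ of size at least $\alpha R^{k-1}$ such that*
$$F_\tau(z')\ge0.99\,F_\tau^{\rm good}(z)$$
*whenever $z'-z\in\mathcal D_\tau+\mathcal D_\tau-\mathcal D_\tau-\mathcal D_\tau$ and $\|z\|_\infty,\|z'\|_\infty\le2R$.*

*Proof.* Apply Theorem 1 to the reference trajectory to obtain $\mathcal A$. Let $n_j$ be the number of aligned cubes of side $R^j$ that meet $\mathcal A$. Since $n_0=|\mathcal A|$ and $n_J=1$, some $j<J$ has
$$n_j/n_{j+1}\ge|\mathcal A|^{1/J}\ge\alpha R^{k-1}.$$
So some cube of side $R^{j+1}$ has at least $\alpha R^{k-1}$ subcubes of side $R^j$ that meet $\mathcal A$. Let $\mathcal D_\tau$ be the set of their positions within that cube.

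Every element of $R^j(\mathcal D_\tau-\mathcal D_\tau)$ is within $\ell_\infty$-distance $R^j$ of $\mathcal A-\mathcal A$. Add two such approximations and multiply by the integer $\gamma/R^j$. This gives $l\in\mathbb Z^{k-1}$ such that $\iota(l)$ is $M$-absorbable and
$$\|l-\gamma(z'-z)\|_\infty\le2\gamma.$$
Let $(d_t,f_t)_t$ be a witness as in Definition 2.

Take a triple $(\xi,S,\Xi)$ that occurs in a good run at $z$ with summary $\tau$. Map it to
$$\xi'=\xi+l-\gamma(z'-z),\qquad S'_0=S_0,\qquad S'_t=S_t+f_{t-1}\ \ (t\ge1),\qquad\Xi'=\tau-S'.$$
This map is injective. Because the run is good, $\xi'$ and $\Xi'$ lie in their ranges, so they have the same probabilities as $\xi$ and $\Xi$. In the corresponding run at $z'$, the starting configuration of window $0$ has changed by $d_0$, and that of window $t\ge1$ has changed by $d_{t-1}$.

Every state involved in the changes to window $t$ is non-rare at step $t$ or at step $t-1$ of the reference trajectory. By Lemma 6(a), it has density at least $\zeta/2$ at step $t$. It is therefore dense at the start of window $t$ in every run with summary $\tau$, and it stays dense after up to $M$ agents are moved.

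Each $d_t$ has sum zero, so all the changes together consist of at most $M$ edits of the kinds in Lemma 7. By (6), $3M\le\beta_0$ and $(1-\epsilon)^M\ge0.99$. Writing $c_t$ and $c'_t$ for the old and new starting configurations, we obtain
$$\prod_tK_{2\beta_0}(c'_t,S'_t)\ge0.99\prod_tK_{\beta_0}(c_t,S_t).$$
Summing over the triples proves the lemma. ∎

For $u,u'\in\{0,1\}^{k-2}$, each padded with a final zero, let $z(u,u')=2q^3(u+u')$.

**Lemma 9.** *There is a nonnegative combination $\psi$ of indicator functions of rectangles, with total weight at most $12\alpha^{-4}$, such that for all $u,u'$,*
$$\sum_{\tau\text{ accepting}}F^{\rm good}_\tau(z(u,u'))\le\psi(u,u')\le\frac1{0.99}\sum_{\tau\text{ accepting}}F_\tau(z(u,u')).$$

*Proof.* For $w\in\{-2q^3,\dots,R-1\}^{k-1}$, let $X_{\tau,w}=\{u:2q^3u+w\in\mathcal D_\tau\}$. There are at most $2R^{k-1}$ shifts $w$, and each $u$ lies in $X_{\tau,w}$ for exactly $|\mathcal D_\tau|$ of them.

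For each accepting $\tau$ and each pair $w,w'$, give the rectangle $X_{\tau,w}\times X_{\tau,w'}$, if nonempty, the weight
$$|\mathcal D_\tau|^{-2}\max F_\tau^{\rm good}(z(u,u')),$$
where the maximum is over the rectangle. The lower bound on $\psi$ is immediate. Lemma 8 applies to any two points of one rectangle, which gives the upper bound. The total weight is at most
$$4\alpha^{-2}\sum_\tau\max_{u,u'}F_\tau^{\rm good}(z(u,u')).$$

To bound this sum, draw $U$ from $\{0,\dots,R-1+4q^3\}^{k-1}$ and $U'$ from $\{0,\dots,R-1\}^{k-1}$, uniformly and independently. Fix $\tau$ and $z=z(u,u')$. With probability at least $\alpha^2/2$, both $U\in z+\mathcal D_\tau$ and $U'\in\mathcal D_\tau$. By Lemma 8,
$$F_\tau^{\rm good}(z)\le3\alpha^{-2}\,\mathbf E F_\tau(U-U').$$
The right side does not depend on $z$, and its sum over $\tau$ is at most $3\alpha^{-2}$. ∎

*Proof of Theorem 2.* In a run at $z(u,u')$, opinion $i\le k-2$ has $x^*+2q^3\gamma(u_i+u_i')\pm q^2\gamma$ supporters, and opinion $k-1$ has $x^*+3q^3\gamma\pm q^2\gamma$. If $u$ and $u'$ are disjoint, opinion $k-1$ wins. If they have exactly one common element, that element wins. In both cases the bias is at least $(q^3-2q^2)\gamma\ge g$.

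View a run as a prefix of an infinite execution. Every good run, and hence every run with an accepting summary, has $nT\pm\epsilon n$ interactions. Its final configuration is therefore within $\epsilon n$ of the configuration after exactly $nT$ interactions.

Suppose $u$ and $u'$ are disjoint. With probability at least $2/3-0.01$, the run is good and at least $2n/3$ agents output $k-1$ after $nT$ interactions. Its summary is then accepting, so $\psi(u,u')\ge0.65$.

Suppose they have exactly one common element. An accepting summary implies that more than $n/3$ agents output the wrong opinion $k-1$ after $nT$ interactions. This has probability at most $1/3$, so $\psi(u,u')\le0.34$.

We amplify this gap by taking a power, as in [10]. Choose a constant $j$ with $0.34^j\le\frac12c_1\,0.65^j$. Intersections of rectangles are rectangles, so $\psi^j$ is a nonnegative combination of rectangles of total weight at most $(12\alpha^{-4})^j$. Lemma 5 gives
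$$0.34^j\ge c_1\,0.65^j-2^{-c_2(k-2)}(12\alpha^{-4})^j.$$
For large $k$, this forces $\log(1/\alpha)=\Omega(k)$. Hence $T=\Omega(kJ/\log^3q)$, and the theorem follows from (6). ∎

## 4 Concluding Remarks

We have shown that comparing opinions two at a time is a nearly optimal way to find the exact plurality, as long as the number of states is at most a small power of $n$. Three questions remain.

First, a factor $\log^4q$ separates the upper and lower bounds. Three of these logarithms come from Lemma 2, and we do not know how many are necessary.

Second, our constant $C$ is large, and the proof says nothing when $k$ or $q$ exceeds $n^{1/C}$. The conjecture of [3] remains open in that range, which includes $k$ close to $\sqrt n$.

Third, for protocols with $O(k\log n)$ states and large $k$, we locate the bias at which fast plurality consensus becomes possible only within a factor $\mathrm{poly}(k,\log n)$ of $\sqrt n$. It would be interesting to determine the trade-off between bias and time inside this range.

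## A Proof of Lemma 1

We generate the labels $\hat Z^j$ for all $j$ together, one coordinate at a time, from independent uniform variables $U_1,U_2,\dots\in(0,1)$.

Suppose the coordinates before $i$ have been generated. Consider the law of $\hat Z_i$ given $\Lambda=j$ and $\hat Z_{<i}=\hat Z^j_{<i}$. Spread the mass of each integer $t$ uniformly over $[t,t+1)$, and let $\varphi_j$ be the quantile function of the resulting distribution. Put
$$\hat Z_i^j=\lfloor\varphi_j(U_i)\rfloor,\qquad\varphi=\sum_j\alpha_j\varphi_j,\qquad\hat Z_i'=\lfloor\varphi(U_i)\rfloor.$$
At the end, draw each $Z^j$ from the law of $Z$ given $\Lambda=j$ and $\hat Z=\hat Z^j$, and set $Z'=\sum_j\alpha_jZ^j$.

Each pair $(Z^j,\hat Z^j)$ has the correct conditional law, and $(Z',\hat Z')$ is finitely supported. We have $|\hat Z_i'-\sum_j\alpha_j\hat Z_i^j|\le1$, which gives the bound on the radius.

For the score, condition on $U_{<i}$. The function $\varphi$ is strictly increasing and piecewise linear, so $\varphi(U_i)$ has differential entropy $\mathbf E\log\varphi'(U_i)$. A density on a unit interval has nonpositive differential entropy, so the entropy of $\lfloor\varphi(U_i)\rfloor$ is at least this value. The slope $\varphi_j'(U_i)$ is the reciprocal of the conditional probability of $\hat Z_i^j$. Since $U_{<i}$ determines $\hat Z'_{<i}$, concavity of the logarithm gives
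$$H(\hat Z'_i\mid\hat Z'_{<i})\ge H(\hat Z_i'\mid U_{<i})\ge\sum_j\alpha_j\mathbf E\log\varphi_j'(U_i)=H(\hat Z_i\mid\hat Z_{<i},\Lambda).$$
The total loss is therefore at most $\sum_iI(\hat Z_i;\Lambda\mid\hat Z_{<i})\le H(\Lambda)$. ∎

## B Proof of Lemma 6

Given $\ell$, the deviation of each reaction count is a martingale of variance at most $\ell$. Apply Kolmogorov's inequality to these $q^2$ martingales and Chebyshev's inequality to $\ell$. The probability that a window is not $\beta_0$-typical is at most $(q^2+1)nh/\beta_0^2\le2q^{-6}$.

Now fix a $2\beta_0$-typical word. Since $\pi_{c^i}(a,b)=x^i(a)x^i(b)+O(1/n)$, we have
$$x^j=x^0+\frac1n\sum_{i<j}\big(\Gamma(x^i)-2x^i\big)+\mathrm{err}^j,\qquad\|\mathrm{err}^j\|_\infty\le\epsilon.$$
The vectors $\tilde x^j=x^j-\mathrm{err}^j$ satisfy $\tilde x^{j+1}=(1-\frac2n)\tilde x^j+\frac1n\Gamma(x^j)-\frac2n\mathrm{err}^j$. Unrolling this recurrence gives
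$$x^j=\Big(1-\frac2n\Big)^jx^0+\frac1n\sum_{i<j}\Big(1-\frac2n\Big)^{j-1-i}\Gamma(x^i)\pm\epsilon.\tag{7}$$

**Part (a).** This follows from (7), because $\Gamma\ge0$ and $\ell/n=h\pm\epsilon$.

**Part (b).** By (a), $\Gamma(x^i)\ge(1-2h)^2\Gamma(x^0)-\epsilon$. Substituting into (7) and using $h(1-2h)^3\ge\Delta$ gives
$$x^\ell\ge(1-2h)x^0+\Delta\Gamma(x^0)-\epsilon.$$
Also, $1-2\Delta=1-2h+12h^2\le(1+\eta/2)(1-2h)$. Hence $\Phi(x^0)\le(1+\eta/2)(x^\ell+\epsilon)$, and (b) follows from $\epsilon\le\eta\zeta/3$.

**Part (c).** Let $\mathrm{in}_s(r)$ be the number of inputs of $r$ that equal $s$. Then $\sum_r\pi_c(r)\,\mathrm{in}_s(r)=2c(s)/n$. By typicality, all partial sums of $\mathrm{in}_s(r_i)-2c^{i-1}(s)/n$ have absolute value at most $4q\beta_0$.

If $s$ is dense, then $c^i(s)\ge\zeta n/8$ by (a), and $c^i(s)$ changes by at most $2$ in each interaction. So the sequence $1/c^i(s)$ has maximum and total variation at most $q^{O(1)}/n$. Summation by parts gives
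$$\sum_{i>j}\frac{\mathrm{in}_s(r_i)}{c^{i-1}(s)}=\frac{2(\ell-j)}n\pm\epsilon.$$
The natural logarithm of the product in (c) equals
$$\sum_sd(s)\sum_{i>j}\frac{\mathrm{in}_s(r_i)}{c^{i-1}(s)}+O\Big(\frac{\ell}{(\zeta n)^2}\Big).$$
The main terms cancel because $d$ has sum zero, and the remainder has absolute value at most $\epsilon$. ∎
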